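\documentclass[11pt,a4paper]{article}
\usepackage[margin=26mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype,enumitem}
\usepackage[hidelinks]{hyperref}
\newcommand{\D}{\mathbb D}
\newcommand{\IC}{\mathbb C}
\newcommand{\IR}{\mathbb R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\one}{\mathbf 1}
\newcommand{\bw}{\bar w}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator*{\esssup}{ess\,sup}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
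\setlist{itemsep=3pt,topsep=4pt}
\title{Convexity of distortion bounds:\\ non-decreasable extremal quasiconformal mappings\thanks{{\bf Keywords.} Teichm\"uller classes, extremal quasiconformal mappings, Reich--Strebel inequality, quasiconformal isotopy. {\bf MSC.} 30C62, 30C75, 30F60.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider the distortion tensors
\[
 G_f=\frac{Df^{T}Df}{J_f}
\]
of the quasiconformal maps in one Teichm\"uller class, on an arbitrary hyperbolic Riemann surface. We prove that the bounded matrix fields which majorise one of these tensors form a convex set. It follows that every Teichm\"uller class contains an extremal map with non-decreasable dilatation. This settles the existence problem left open by Shen--Chen, Zhou--Zhang--Chen and G.~Yao.

On the disk, two extremal maps can take different values at a point exactly when some extremal map has less than maximal dilatation near that point. On every hyperbolic surface, the $K$-quasiconformal maps in a class form a contractible set whenever there are any, and all balls in Teichm\"uller space are contractible. Finally, a Teichm\"uller trivial $K$-quasiconformal map is a composition of trivial $K_1$- and $K_2$-quasiconformal maps whenever $K_1+K_2\geq K+1$, and this condition is sharp.
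\end{abstract}

\begingroup\small\tableofcontents\endgroup

\section{Introduction}
Let $X$ and $Y$ be hyperbolic Riemann surfaces, of any topological type, and let $\tau$ be a Teichm\"uller class of quasiconformal homeomorphisms $X\to Y$. For $X=Y=\D$, this is the set of quasiconformal extensions of one quasisymmetric circle map. With $\mu_f=f_{\bar z}/f_z$, write
\begin{equation}\label{basic}
 K_f=\frac{1+|\mu_f|}{1-|\mu_f|},\qquad
 K(f)=\esssup_XK_f,\qquad
 K(\tau)=\min_{f\in\tau}K(f).
\end{equation}
A map attaining $K(\tau)$ is \emph{extremal}. On the disk a class may have many extremal maps, so one asks for an extremal map which is also optimal pointwise. Call $f\in\tau$ \emph{non-decreasable} if
\begin{equation}\label{nondecreasable}
 g\in\tau,\quad |\mu_g|\leq|\mu_f|\ \text{ a.e.}\qquad\Longrightarrow\qquad g=f.
\end{equation}
The notion is due to Reich. The problem is whether every class contains a map which is both extremal and non-decreasable.

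Shen and Chen \cite{SC} proved that every class on the disk contains non-decreasable maps, but their maps need not be extremal. Zhou, Zhang and Chen \cite{ZZC} found extremal maps with a weaker property, which excludes only a uniform decrease on an open set. G.~Yao \cite{Yao1,Yao2} constructed classes with many non-decreasable extremals, proved the infinitesimal version of the weaker result, and recorded the general problem as open.

Compactness gives an extremal map for which $|\mu_f|$ is minimal. The difficulty is to exclude a second map with the same modulus. For infinitesimal classes one averages the two coefficients. The average of two Teichm\"uller equivalent coefficients, however, is usually not equivalent to them. We show that an averaging operation nevertheless exists at the level of upper bounds for the tensor
\[
 G_f=J_f^{-1}Df^{T}Df .
\]

The starting point is the comparison of Martin and C.~Yao \cite[Lemma 9.1 and Theorem 9.8]{MY}. They bound the distortion of a competitor below by its stretch along the trajectories of a Hopf differential, and integrate that stretch by the Reich--Strebel inequality. As a result their energy has to be convex only in the principal stretch ratio. The stretch in question is a linear function of the competitor's tensor. We therefore apply the comparison to averages of tensors, which need not come from maps, and prove its converse.

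\subsection{Main results}
A \emph{field} on $X$ is a bounded measurable family $\Gamma$ of symmetric endomorphisms of the tangent planes. We write $\Gamma[e]=\langle\Gamma e,e\rangle$ for unit vectors $e$. Inequalities between fields are inequalities of quadratic forms, almost everywhere. Let $\cP(X)$ be the set of positive fields with $\det\Gamma\geq1$, and put
\[
 \cF(\Gamma)=\{f\in\tau:G_f\leq\Gamma\}.
\]
We call $\Gamma$ \emph{admissible} for $\tau$ if $\cF(\Gamma)\neq\emptyset$. A quasiconformal map $f:X\to Y$ carries $\Gamma$ to the field
\begin{equation}\label{push}
 f_\sharp\Gamma=\bigl(J_f\,(Df)^{-T}\,\Gamma\,(Df)^{-1}\bigr)\circ f^{-1}
\end{equation}
on $Y$. Let $Q(Y)$ be the space of integrable holomorphic quadratic differentials, and $e_\phi$ the horizontal unit direction of $\phi\in Q(Y)\setminus\{0\}$.

\begin{mainthm}[Convexity of distortion bounds]\label{thm-A}
For $\Gamma\in\cP(X)$ the following are equivalent:
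\begin{enumerate}[label=\textup{(\alph*)}]
\item $\Gamma$ is admissible for $\tau$;
\item for every $f\in\tau$ and every $\phi\in Q(Y)$,
\begin{equation}\label{criterion}
 \int_Y|\phi|\,(f_\sharp\Gamma)[e_\phi]\geq\int_Y|\phi|.
\end{equation}
\end{enumerate}
Consequently the admissible fields form a convex set. For $f_0,f_1\in\tau$ and $0\leq s\leq1$ there is $f\in\tau$ with
\begin{equation}\label{convex}
 G_f\leq(1-s)G_{f_0}+sG_{f_1},\qquad\text{and hence}\qquad
 K_f\leq(1-s)K_{f_0}+sK_{f_1}\quad\text{a.e.}
\end{equation}
\end{mainthm}

The existence problem has a positive answer in the following stronger form.

\begin{mainthm}[Non-decreasable extremals]\label{thm-B}
Let $\tau$ be any Teichm\"uller class.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For every $g\in\tau$ there is a non-decreasable $f\in\tau$ with $|\mu_f|\leq|\mu_g|$ almost everywhere. In particular, $\tau$ contains a non-decreasable extremal map.
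\item Let $m$ be a finite measure on $X$ with positive density with respect to area. Let $P:[1,\infty)\to\IR$ be continuous, strictly increasing and strictly convex. For every admissible $\Gamma$, the energy $\int_XP(K_f)\,dm$ has exactly one minimiser in $\cF(\Gamma)$.
\end{enumerate}
\end{mainthm}

Following Li \cite{Li}, an extremal map is of \emph{landslide type} if its dilatation is bounded below $K(\tau)$ on some disk, that is, if the essential supremum of $K_f$ there is less than $K(\tau)$. Such a map is never uniquely extremal. Unique extremality was characterised by Bo\v zin, Lakic, Markovi\'c and Mateljevi\'c \cite{BLMM} in terms of sequences of quadratic differentials. The next theorem shows that landslides account for all non-uniqueness on the disk.

\begin{mainthm}[Where extremal maps differ]\label{thm-C}
Let $X=Y=\D$, and let $U$ be the open set of points at which two extremal maps of $\tau$ take different values. Then $z_0\in U$ if and only if some extremal map has $\esssup_BK_f<K(\tau)$ for a disk $B$ about $z_0$. There is one non-decreasable extremal map $f$ such that
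\[
 \esssup_EK_f<K(\tau)\qquad\text{for every compact }E\subset U.
\]
In particular, either the extremal map is unique or $\tau$ contains an extremal map of landslide type.
\end{mainthm}

We give $\tau$ the metric $d(f,g)=\log K(f\circ g^{-1})$, which induces the $L^\infty$ topology on Beltrami coefficients. Let $M(X)$ be the unit ball of Beltrami coefficients and $T(X)$ the Teichm\"uller space.

\begin{mainthm}[Isotopies and contractibility]\label{thm-D}
Let $X$ be any hyperbolic Riemann surface.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Any $f_0,f_1\in\tau$ are joined by an isotopy $f_s\in\tau$ such that $f_s$ satisfies \eqref{convex} and
\[
 d(f_s,f_{s'})\leq\bigl(K(f_1\circ f_0^{-1})-1\bigr)|s-s'|.
\]
\item $\cF(\Gamma)$ is contractible for every admissible $\Gamma$. In particular, so are the set of extremal maps in $\tau$ and the set of $K$-quasiconformal maps in $\tau$, for each $K\geq K(\tau)$.
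\item For every $\epsilon>0$, the projection $M(X)\to T(X)$ has a continuous section whose value at each $\tau$ has maximal dilatation at most $e^\epsilon K(\tau)$. Every open or closed ball of the Teichm\"uller metric is contractible.
\end{enumerate}
\end{mainthm}

Douady and Earle \cite{DE} obtained a continuous section, and the contractibility of $T(X)$, from the barycentric extension. Earle and McMullen \cite{EM} used that extension to join equivalent maps through uniformly quasiconformal maps. Part (i) shows that the isotopy need not increase the dilatation at any point. For example, if $f_0$ and $f_1$ are conformal on a measurable set, then so is every $f_s$. This is an ambient version, with no finiteness hypothesis, of Fortier Bourque's theorem \cite{FB} that homotopic conformal embeddings of finite type surfaces are isotopic through conformal embeddings.

A self-map is \emph{trivial} if it belongs to the class of the identity. Reich \cite{ReichDec} studied the decomposition of trivial maps of the disk into trivial maps of smaller dilatation. For two factors we find the exact answer.

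\begin{mainthm}[Sharp factorisation of trivial maps]\label{thm-E}
Let $f$ be a trivial $K$-quasiconformal self-map of $X$. If $K_1,\dots,K_n\geq1$ and
\begin{equation}\label{sum}
 \sum_{j=1}^n(K_j-1)\geq K-1,
\end{equation}
then $f=f_n\circ\cdots\circ f_1$ with $f_j$ trivial and $K(f_j)\leq K_j$. For every $K>1$ there is a trivial $K$-quasiconformal self-map of $\D$ for which \eqref{sum} is also necessary when $n=2$.
\end{mainthm}

The last assertion shows that the arithmetic mean in \eqref{convex} cannot be replaced by the midpoint in the hyperbolic plane of conformal structures: that would give $K_1=K_2=\sqrt K$.

The proof of Theorem~\ref{thm-A} has two steps. The Hahn--Banach theorem turns \eqref{criterion} into a solution of the linearised problem at $f$. That solution would lower the least admissible multiple of $\Gamma$ if this multiple exceeded one. For a constant scalar bound this is the scheme of Hamilton's necessary condition for extremality \cite{Ham}. Variable scalar bounds were treated by Reich \cite{ReichBound}, Gardiner \cite{Gar} and Sakan \cite{Sak}. We have not found the convexity statement, or Theorems~\ref{thm-C}--\ref{thm-E}, in the literature. Theorem~\ref{thm-C} needs in addition H\"ormander's weighted $\bar\partial$ inequality, and Theorem~\ref{thm-D} adapts Michael's selection argument. We do not settle Theorem~\ref{thm-C} on other surfaces, or the sharp form of \eqref{sum} for $n\geq3$.

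\subsection{A dictionary for distortion tensors}
In a conformal coordinate, regard a unit vector $e$ as a complex number. Every field has the form
\begin{equation}\label{coordinates}
 \Gamma[e]=\gamma+\re(\beta\bar e^{\,2}),
\end{equation}
where $\gamma$ is a real function and $\beta$ is a Beltrami differential. We write $\Gamma=(\gamma,\beta)$. The eigenvalues are $\gamma\pm|\beta|$.

\begin{lemma}[Tensors, coefficients and dilatations]\label{dictionary}
The following statements hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\cP(X)=\{(\gamma,\beta):\gamma\geq\sqrt{1+|\beta|^2}\}$, which is convex. Its members are uniformly positive.
\item $G_f=(\gamma_f,\beta_f)$, where
\[
 \gamma_f=\frac{1+|\mu_f|^2}{1-|\mu_f|^2},\qquad
 \beta_f=\frac{2\mu_f}{1-|\mu_f|^2}.
\]
Its eigenvalues are $K_f^{\pm1}$. Thus $G_f\leq DI$ means $K_f\leq D$. These formulas give a homeomorphism from $M(X)$ onto the fields in $\cP(X)$ of determinant one, in the norm topologies.
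\item The operation $f_\sharp$ is linear and bijective, preserves order in both directions, and preserves determinants. It satisfies $f_\sharp G_{g\circ f}=G_g$. At almost every $z$, the three conditions
\[
 G_g(z)\leq cG_f(z),\qquad G_f(z)\leq cG_g(z),\qquad K_{g\circ f^{-1}}(f(z))\leq c
\]
are equivalent.
\item If $K_f,K_g\leq K$, then
\begin{equation}\label{gap}
 \tfrac12(G_f+G_g)\leq\Bigl(K-\frac{|\beta_f-\beta_g|^2}{4K}\Bigr)I.
\end{equation}
\item For $\phi\in Q(Y)$ and a field $(\gamma,\beta)$ on $Y$, one has $|\phi|\,(\gamma,\beta)[e_\phi]=\gamma|\phi|+\re(\beta\phi)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) follows from the eigenvalues and boundedness. For (ii), use
\[
 G_f[e]=\frac{|1+\mu_f\bar e^{\,2}|^2}{1-|\mu_f|^2},\qquad \mu_f=\frac{\beta_f}{1+\gamma_f}.
\]
Part (iii) is the chain rule, together with the fact that the eigenvalues of $G_{g\circ f^{-1}}$ are reciprocal. For (iv), assume $K>1$ and put $b=(K-K^{-1})/2$. Then $|\beta_f|,|\beta_g|\leq b$ and $\gamma_f,\gamma_g\leq K-b$. The parallelogram law gives
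\[
 \tfrac12|\beta_f+\beta_g|\leq\sqrt{b^2-\tfrac14|\beta_f-\beta_g|^2}
 \leq b-\frac{|\beta_f-\beta_g|^2}{8b},
\]
and $8b\leq4K$. For (v), note that $\bar e_\phi^{\,2}=\phi/|\phi|$.
\end{proof}

\section{Preliminaries}
\subsection{Conventions}
Quasiconformal maps preserve orientation. Two quasiconformal homeomorphisms $X\to Y$ are \emph{equivalent} if they have lifts to $\D$ which agree on the unit circle. The Teichm\"uller classes are the equivalence classes. A member of $\tau$ is determined by its Beltrami coefficient, since two lifts with the same coefficient and boundary values coincide. We identify $\tau$ with the corresponding point of $T(X)$, and write $G(\mu)$ for the tensor determined by $\mu\in M(X)$.

Integrals involving quadratic differentials are taken against area in conformal coordinates. A bounded Beltrami differential $\nu$ on $Y$ is \emph{infinitesimally trivial} if $\int_Y\nu\phi=0$ for all $\phi\in Q(Y)$.

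We shall often use the following observation. If $\Gamma\in\cP(X)$ has determinant one and $G_f\leq\Gamma$, then $G_f=\Gamma$.

\subsection{The classical results that are used}
\begin{proposition}[Main inequality, variations and compactness]\label{classical}
The following statements hold on all hyperbolic Riemann surfaces.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $g$ is a trivial self-map of $Y$ and $\phi\in Q(Y)$, then
\begin{equation}\label{RS}
 \int_Y|\phi|\leq\int_Y|\phi|\,\frac{\bigl|1+\mu_g\phi/|\phi|\bigr|^2}{1-|\mu_g|^2}
 =\int_Y|\phi|\,G_g[e_\phi].
\end{equation}
This is the Reich--Strebel inequality \cite{RS,Str}; see also \cite[Chapter 4]{GL}.
\item The projection $M(Y)\to T(Y)$ is a holomorphic split submersion. The kernel of its differential at $0$ consists of the infinitesimally trivial differentials \cite{GL,Nag}. In particular, a continuous local section passes through every point of $M(Y)$. For infinitesimally trivial $\nu$ there are trivial maps $g_\epsilon$ with
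\[
 \|\mu_{g_\epsilon}-\epsilon\nu\|_\infty=O(\epsilon^2)\qquad(\epsilon\to0).
\]
\item A sequence of $K$-quasiconformal self-maps of $\D$ with common boundary values has a subsequence converging uniformly to a $K$-quasiconformal map with those boundary values. The derivatives converge weakly in $L^2_{\rm loc}$ and the Jacobians converge as distributions \cite{AIM}.
\end{enumerate}
\end{proposition}

\subsection{Weak limits of admissible fields}
The next lemma is a form of the familiar lower semicontinuity of distortion.

\begin{lemma}[Closedness]\label{closed}
If a bounded sequence of fields $\Gamma_n$, admissible for $\tau$, converges weak-$*$ to $\Gamma$, then $\Gamma$ is admissible for $\tau$.
\end{lemma}
\begin{proof}
Choose $f_n\in\cF(\Gamma_n)$, and lift these maps with common boundary values. They are uniformly quasiconformal. By Proposition~\ref{classical}(iii), a subsequence of the lifts converges. The lifts all induce the same isomorphism of covering groups, so the limit descends to some $f\in\tau$.

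Work with the lifts. For a constant unit vector $e$ and a constant vector $b$,
\[
 \Gamma_n[e]\geq\frac{|Df_n\,e|^2}{J_{f_n}}\geq2\langle Df_n\,e,b\rangle-J_{f_n}|b|^2 .
\]
Both outer expressions converge as distributions. Hence $\Gamma[e]\geq2\langle Df\,e,b\rangle-J_f|b|^2$ almost everywhere. Use countable dense sets of $e$ and $b$, and take the supremum over $b$. Since $J_f>0$ almost everywhere, this gives $\Gamma\geq G_f$.
\end{proof}

\section{The comparison for fields and its converse}
\subsection{The linearised problem}
At the identity, the tensor of a map with small coefficient $\mu$ is $I+(0,2\mu)+O(|\mu|^2)$. The linearised form of $G_g\leq\Lambda$ is therefore $I+(0,\nu)\leq\Lambda$, with $\nu$ infinitesimally trivial.

\begin{lemma}[Solving the linearised inequality]\label{linear}
Suppose $\Lambda=(\gamma,\beta)\in\cP(Y)$ satisfies
\[
 \int_Y|\phi|\,\Lambda[e_\phi]\geq\int_Y|\phi|\qquad(\phi\in Q(Y)).
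\]
Then there is an infinitesimally trivial $\nu$ with $|\beta-\nu|\leq\gamma-1$ almost everywhere. Equivalently, $I+(0,\nu)\leq\Lambda$.
\end{lemma}
\begin{proof}
Apply the hypothesis to $e^{i\theta}\phi$ for all $\theta$. Lemma~\ref{dictionary}(v) gives
\[
 \Bigl|\int_Y\beta\phi\Bigr|\leq\int_Y(\gamma-1)|\phi|\qquad(\phi\in Q(Y)).
\]
Since $\gamma\geq1$ is bounded, the right side is a continuous seminorm on the space of all integrable measurable quadratic differentials. By the Hahn--Banach theorem, $\phi\mapsto\int\beta\phi$ extends to this space with the same bound. The extension is integration against a Beltrami differential $\kappa$, and the bound forces $|\kappa|\leq\gamma-1$ almost everywhere. Take $\nu=\beta-\kappa$. The eigenvalues of $\Lambda-I-(0,\nu)$ are $\gamma-1\pm|\kappa|\geq0$.
\end{proof}

\subsection{The least admissible multiple of a field}
\begin{proposition}[Failure of the comparison at an optimal map]\label{least}
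Let $\Gamma\in\cP(X)$. There is a least $t\geq1$ for which $t\Gamma$ is admissible. If $t>1$ and $f\in\cF(t\Gamma)$, then there is no $t'\in[1,t)$ such that
\begin{equation}\label{tprime}
 t'\int_Y|\phi|\,(f_\sharp\Gamma)[e_\phi]\geq\int_Y|\phi|\qquad\text{for all }\phi\in Q(Y).
\end{equation}
\end{proposition}
\begin{proof}
Large multiples of $\Gamma$ are admissible because $\Gamma$ is uniformly positive. Lemma~\ref{closed} shows that the least one exists.

Suppose \eqref{tprime} holds with $1\leq t'<t$, and put $\Lambda=f_\sharp\Gamma$. Since $f_\sharp G_f=I$, we have $I\leq t\Lambda$. Lemma~\ref{linear}, applied to $t'\Lambda\in\cP(Y)$, gives an infinitesimally trivial $\nu$ with $I+(0,\nu)\leq t'\Lambda$. Choose trivial maps $g_\epsilon$ with $\mu_{g_\epsilon}=\epsilon\nu/2+O(\epsilon^2)$ in $L^\infty$. For small $\epsilon>0$,
\begin{align*}
 G_{g_\epsilon}&\leq I+\epsilon(0,\nu)+C\epsilon^2I\\
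 &=(1-\epsilon+C\epsilon^2)I+\epsilon\bigl(I+(0,\nu)\bigr)
 \leq\bigl(t-\epsilon(t-t')+Ct\epsilon^2\bigr)\Lambda .
\end{align*}
For sufficiently small $\epsilon$ the last factor is a number $t''\in(1,t)$. By Lemma~\ref{dictionary}(iii), the map $g_\epsilon\circ f\in\tau$ has tensor at most $t''\Gamma$. This contradicts the choice of $t$.
\end{proof}

Multiplying the whole field by $t$ leaves room for the quadratic error everywhere, including the points where $\det\Gamma=1$. This is why no lower bound for $\det\Gamma-1$ is needed.

\subsection{Proof of Theorem~\ref{thm-A}}
\begin{proof}[Proof of Theorem~\ref{thm-A}]
Suppose $f_0\in\cF(\Gamma)$ and $f\in\tau$. The map $g=f_0\circ f^{-1}$ is trivial, and $G_g=f_\sharp G_{f_0}\leq f_\sharp\Gamma$. Thus \eqref{RS} gives \eqref{criterion}.

Conversely, assume (b). Then \eqref{tprime} holds with $t'=1$ at every $f\in\tau$. Proposition~\ref{least} forces $t=1$, which is (a).

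Every admissible field lies in the convex set $\cP(X)$, and the left side of \eqref{criterion} is linear in $\Gamma$. So the admissible fields form a convex set. Taking largest eigenvalues gives the second inequality in \eqref{convex}.
\end{proof}

\begin{corollary}[A Lipschitz isotopy]\label{isotopy}
Theorem~\textup{\ref{thm-D}(i)} holds.
\end{corollary}
\begin{proof}
Put $L=K(f_1\circ f_0^{-1})-1$. We define $f_s$ at dyadic parameters by induction. Suppose $a$ and $b$ are the maps at consecutive multiples of $2^{-n}$, with $K(a\circ b^{-1})\leq1+2^{-n}L$. At the middle parameter choose $c\in\tau$ with $G_c\leq(G_a+G_b)/2$. By Lemma~\ref{dictionary}(iii),
\[
 G_c\leq(1+2^{-n-1}L)G_a,\qquad G_c\leq(1+2^{-n-1}L)G_b .
\]
This continues the induction. The bound \eqref{convex} passes from $a$ and $b$ to $c$, and the triangle inequality gives $d(f_s,f_{s'})\leq L|s-s'|$ for dyadic $s,s'$.

The bounded family $G_{f_s}$ is thus Lipschitz in $L^\infty$ and extends to $[0,1]$. Each limiting field has determinant one and is admissible by Lemma~\ref{closed}, so it is the tensor of a member of $\tau$. Both estimates pass to the limit. Lifts with fixed boundary values depend continuously on their coefficients \cite{AIM}, so this path is an isotopy.
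\end{proof}

\section{Non-decreasable extremals}
\subsection{Uniqueness under a distortion constraint}
\begin{proposition}[The constrained minimiser]\label{minimiser}
Under the hypotheses of Theorem~\textup{\ref{thm-B}(ii)}, the energy $\int_XP(K_f)\,dm$ has exactly one minimiser in $\cF(\Gamma)$.
\end{proposition}
\begin{proof}
For $\Lambda=(\gamma,\beta)\in\cP(X)$ set
\[
 E(\Lambda)=\int_XP(\gamma+|\beta|)\,dm .
\]
The energy of $f$ is $E(G_f)$. The functional $E$ is increasing and convex. It is continuous in $L^1(m)$ on bounded sets of fields, and hence lower semicontinuous under bounded weak-$*$ convergence.

Take a minimising sequence with $G_{f_n}\to\Lambda$ weak-$*$. Then $\Lambda\leq\Gamma$, and Lemma~\ref{closed} gives $f\in\tau$ with $G_f\leq\Lambda$. Hence $E(G_f)\leq E(\Lambda)\leq\liminf E(G_{f_n})$, and $f$ is a minimiser.

Let $f_0,f_1$ be minimisers, with tensors $(\gamma_0,\beta_0)$ and $(\gamma_1,\beta_1)$. By Theorem~\ref{thm-A} there is $f\in\tau$ with $G_f\leq(G_{f_0}+G_{f_1})/2$. It belongs to $\cF(\Gamma)$, and
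\[
 P(K_f)\leq P\Bigl(\frac{\gamma_0+\gamma_1}2+\frac{|\beta_0+\beta_1|}2\Bigr)
 \leq P\Bigl(\frac{K_{f_0}+K_{f_1}}2\Bigr)
 \leq\frac{P(K_{f_0})+P(K_{f_1})}2 .
\]
Minimality forces equality throughout, almost everywhere. Strict convexity gives $K_{f_0}=K_{f_1}$, so $|\beta_0|=|\beta_1|$. Strict monotonicity gives $|\beta_0+\beta_1|=|\beta_0|+|\beta_1|$. Therefore $\beta_0=\beta_1$, and $f_0=f_1$.
\end{proof}

The hypothesis on $P$ is the convexity in the principal stretch ratio isolated in \cite{MY}. Here no Hopf differential of the minimiser is needed. This matters when $\Gamma=K(\tau)I$, since the constraint then leaves no uniform room for variations.

\subsection{Proof of Theorem~\ref{thm-B}}
\begin{proof}[Proof of Theorem~\ref{thm-B}]
Part (ii) is Proposition~\ref{minimiser}. For (i), fix any $m$ as in (ii), take $P(K)=K^2$, and let $f$ be the minimiser in $\cF(K_gI)$. Then $|\mu_f|\leq|\mu_g|$. Suppose $h\in\tau$ has $|\mu_h|\leq|\mu_f|$ almost everywhere. Then $h\in\cF(K_gI)$, and its energy is at most that of $f$. Uniqueness gives $h=f$, which is \eqref{nondecreasable}. If $g$ is extremal, so is $f$.
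\end{proof}

\section{Where extremal maps differ}
In this section $X=Y=\D$. By \eqref{gap}, averaging two extremal maps lowers the dilatation wherever their coefficients differ. That set is only measurable, and the gain need not be uniform on any disk. We move the gain to a disk by an estimate for quadratic differentials.

\subsection{A weighted estimate for the displacement}
\begin{lemma}[Displacement of a trivial map]\label{displacement}
There are absolute constants $k_0,C_0>0$ with the following property. If $g$ is a trivial self-map of $\D$ with $k=\|\mu_g\|_\infty\leq k_0$, then
\begin{equation}\label{disp}
 \int_\D|\phi|\,\bigl(|g(w)-w|-C_0k^2\bigr)_+^2\leq4e\int_\D|\phi|\,|\mu_g|^2
 \qquad(\phi\in Q(\D)).
\end{equation}
\end{lemma}
\begin{proof}
Write $\mu=\mu_g$ and take $k_0\leq1/2$. By \eqref{RS}, Lemma~\ref{linear} applies to $G_g$. Dividing the resulting differential by two gives an infinitesimally trivial $\nu$ with
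\begin{equation}\label{numu}
 |\nu-\mu|\leq\frac{|\mu|^2+|\mu|^3}{1-|\mu|^2}\leq2|\mu|^2,\qquad|\nu|\leq2|\mu| .
\end{equation}
Extend $\mu$ and $\nu$ by zero, and let $V=\cC\nu$ be the Cauchy transform. For $|w|>1$ the Cauchy kernel belongs to $Q(\D)$, so $V(w)=0$. Thus $V$ is bounded, $V\in W^{1,2}_0(\D)$ and $V_{\bw}=\nu$.

Extended by the identity, $g$ is the principal solution for $\mu$. Let $\mathcal S$ be the Beurling transform, and require $k_0\|\mathcal S\|_{L^4\to L^4}\leq1/2$. Then
\[
 g(w)-w=\cC\bigl[(I-\mu\mathcal S)^{-1}\mu\bigr](w),\qquad
 \|(I-\mu\mathcal S)^{-1}\mu-\mu\|_{L^4}\leq Ck^2;
\]
see \cite[Chapter 5]{AIM}. The Cauchy transform maps $L^4(\D)$ boundedly to $L^\infty$. Together with \eqref{numu}, this gives
\begin{equation}\label{gV}
 |g(w)-w-V(w)|\leq C_0k^2 .
\end{equation}

For a smooth real weight $\psi$ on $\overline\D$ and $V\in C_c^\infty(\D)$, integration by parts gives H\"ormander's identity \cite{Hor}
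\[
 \int_\D|V_{\bw}|^2e^\psi=\int_\D|V_w+\psi_wV|^2e^\psi+\int_\D\psi_{w\bw}|V|^2e^\psi .
\]
It extends to $W_0^{1,2}(\D)$. For a polynomial $\phi$, take $\psi=|w|^2+\frac12\log(|\phi|^2+\epsilon)$, so that $\psi_{w\bw}\geq1$. Letting $\epsilon\downarrow0$ yields
\[
 \int_\D|\phi||V|^2\leq e\int_\D|\phi||\nu|^2 .
\]
Polynomials are dense in $Q(\D)$, and $V,\nu$ are bounded, so this holds for all $\phi\in Q(\D)$. Now use \eqref{numu} and \eqref{gV}.
\end{proof}

\subsection{Lowering the dilatation near a point which moves}
\begin{proposition}[Uniform room on a disk]\label{room}
Suppose $f_0,f_1\in\tau$ are extremal and $\eta=|f_0(z_0)-f_1(z_0)|>0$. Then some extremal map satisfies $\esssup_BK_f<K(\tau)$ for a disk $B$ about $z_0$.
\end{proposition}
\begin{proof}
Put $K=K(\tau)$. Since $f_0\neq f_1$, we have $K>1$. Constants $C,c>0$ below depend only on $K$.

\emph{A close pair of extremals.}
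The isotopy of Corollary~\ref{isotopy} consists of extremal maps. Divide it into $n\geq2$ equal steps, and put $\epsilon=1/n$. The end maps $a,b$ of some step satisfy
\[
 |a(z_0)-b(z_0)|\geq\eta\epsilon,\qquad d(a,b)\leq(K^2-1)\epsilon .
\]
In particular $\sigma:=|\beta_a-\beta_b|\leq C\epsilon$. Choose a disk $B\Subset\D$ about $z_0$ on which $|a-b|\geq\eta\epsilon/2$. We shall fix $\epsilon$ in terms of $K$ and $\eta$, and then take $0<\delta\leq\epsilon$ small.

\emph{The proposed bound.}
Set
\[
 M=\tfrac12(G_a+G_b),\qquad \Gamma_0=M+\frac{\sigma^2}{4K}I,\qquad
 \Gamma=\Gamma_0+\delta\one_B(I-\Gamma_0).
\]
All three fields lie in $\cP(\D)$. By \eqref{gap}, $\Gamma_0\leq KI$. Hence $\Gamma\leq KI$ everywhere and $\Gamma\leq(K-\delta(K-1))I$ on $B$. It is enough to show that $\Gamma$ is admissible.

Let $t\geq1$ be least with $t\Gamma$ admissible, and suppose $t>1$. Since $M$ is admissible and $\Gamma\geq(1-\delta)M$, we have $t-1\leq2\delta\leq1$. Choose $f\in\cF(t\Gamma)$. Then $K(f)\leq2K$.

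\emph{Two trivial maps.}
The function $\beta\mapsto\sqrt{1+|\beta|^2}$ is $1$-Lipschitz, so $M\leq G_a+\sigma I$. Also $I\leq KG_a$. Therefore
\[
 G_f\leq t\Gamma\leq(1+C\varrho)G_a,\qquad \varrho:=\sigma+(t-1)+\delta\one_B ,
\]
and the same holds with $b$ in place of $a$. By Lemma~\ref{dictionary}(iii), the trivial maps $g_a=a\circ f^{-1}$ and $g_b=b\circ f^{-1}$ satisfy
\begin{equation}\label{rho}
 |\mu_{g_a}|\circ f,\ \ |\mu_{g_b}|\circ f\ \leq\ C\varrho\ \leq\ C'\epsilon ,
\end{equation}
where $C'$ depends only on $K$. Fix $\epsilon$ so small that $C'\epsilon\leq k_0$ and $C_0(C'\epsilon)^2\leq\eta\epsilon/8$.

On $f(B)$ we have $|g_a-g_b|\geq\eta\epsilon/2$. So at each point of $f(B)$, one of the two maps has displacement at least $\eta\epsilon/4$. Add the two inequalities \eqref{disp} and use \eqref{rho}. With $\tilde\sigma=\sigma\circ f^{-1}$, this gives
\[
 \Bigl(\frac{\eta\epsilon}8\Bigr)^2\int_{f(B)}|\phi|
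 \leq C\int_\D|\phi|\bigl(\tilde\sigma^2+(t-1)^2+\delta^2\one_{f(B)}\bigr).
\]
For small $\delta$ the last term is absorbed by the left side. Thus there is $C_1$, depending on $K,\eta,\epsilon$ but not on $\delta$, $f$ or $\phi$, such that
\begin{equation}\label{transfer}
 \int_{f(B)}|\phi|\leq C_1\int_\D|\phi|\bigl(\tilde\sigma^2+(t-1)^2\bigr)
 \qquad(\phi\in Q(\D)).
\end{equation}

\emph{The comparison at $f$.}
We have $\Gamma\geq M+(4K)^{-1}\sigma^2I-\delta K\one_BI$, and the eigenvalues of $f_\sharp I$ lie between $(2K)^{-1}$ and $2K$. Since $M$ satisfies \eqref{criterion},
\[
 \int_\D|\phi|\,(f_\sharp\Gamma)[e_\phi]
 \geq\int_\D|\phi|+c\int_\D|\phi|\tilde\sigma^2-C\delta\int_{f(B)}|\phi| .
\]
Take $\delta$ so small that $CC_1\delta\leq\min\{c,1/4\}$. By \eqref{transfer},
\[
 \int_\D|\phi|\,(f_\sharp\Gamma)[e_\phi]\geq\Bigl(1-\frac{(t-1)^2}4\Bigr)\int_\D|\phi| .
\]
This is \eqref{tprime} with $t'=(1-(t-1)^2/4)^{-1}$. Since $1<t\leq2$, we have $t(t-1)<4$, which is equivalent to $t'<t$. This contradicts Proposition~\ref{least}. Hence $t=1$.
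\end{proof}

\subsection{Proof of Theorem~\ref{thm-C}}
\begin{proof}[Proof of Theorem~\ref{thm-C}]
One implication is Proposition~\ref{room}. Conversely, suppose an extremal map $f$ has $\esssup_BK_f<K(\tau)$ on a disk $B$ about $z_0$. Let $g$ be a diffeomorphism which is the identity off a compact subset of $B$, is $C^1$-close to the identity, and moves $z_0$. Then $f\circ g$ is extremal and differs from $f$ at $z_0$.

If $U$ is empty, the extremal map is unique, and is therefore non-decreasable. Otherwise cover $U$ by disks $B_j$, $j\geq1$, with extremal maps $f_j$ such that $K_{f_j}\leq K(\tau)-\delta_j$ on $B_j$, where $\delta_j>0$. The field
\[
 \Gamma=\sum_{j\geq1}2^{-j}G_{f_j}
\]
is a norm limit of convex combinations of admissible fields. It is admissible by Theorem~\ref{thm-A} and Lemma~\ref{closed}. It satisfies $\Gamma\leq K(\tau)I$ everywhere and $\Gamma\leq(K(\tau)-2^{-j}\delta_j)I$ on $B_j$. Choose $g\in\cF(\Gamma)$ and apply Theorem~\ref{thm-B}(i) to $g$. Each compact subset of $U$ is covered by finitely many $B_j$, so the resulting map has the required properties.
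\end{proof}

\section{Continuous selection and contractibility}
We return to an arbitrary hyperbolic surface. The map in Theorem~\ref{thm-A} is not unique and need not depend continuously on the field. We obtain a continuous choice by repeated averaging with partitions of unity, as in Michael's theorem \cite{Mic}. Each averaging brings the determinant closer to one.

\subsection{Two matrix inequalities}
\begin{lemma}[Squeezing and averaging]\label{matrices}
Let $B$ be a positive symmetric $2\times2$ matrix with $\det B\leq d^2$, where $d\geq1$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $0<A\leq B$ and $\det A\geq1$, then $A\geq d^{-2}B$.
\item If $0<A_j\leq B$ and $\det A_j=1$, then every convex combination $A$ of the $A_j$ satisfies $\sqrt{\det A}\leq(d+d^{-1})/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
After a congruence of determinant one, we may assume $B=bI$ with $b\leq d$. In (i), the larger eigenvalue of $A$ is at most $b$, so the smaller is at least $1/b\geq b/d^2$. In (ii), each $A_j$ has trace at most $d+d^{-1}$. So does $A$, and $2\sqrt{\det A}\leq\operatorname{tr}A$.
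\end{proof}

\subsection{The selection theorem}
\begin{proposition}[Continuous choice below a field]\label{selection}
Let $Z$ be a metrisable space. Let
\[
 \tau:Z\to T(X),\qquad\Gamma:Z\to\cP(X),\qquad\epsilon:Z\to(0,1]
\]
be continuous, with the norm topology on fields. Suppose $\Gamma(p)$ is admissible for $\tau(p)$ for all $p$. Then there is a continuous $\mu:Z\to M(X)$ such that $\mu(p)$ represents $\tau(p)$ and
\[
 G(\mu(p))\leq e^{\epsilon(p)}\Gamma(p).
\]
If $\tau$ is constant and $\Gamma(p)\leq\Gamma^*$ for one field $\Gamma^*$ and all $p$, we may also require $G(\mu(p))\leq\Gamma^*$.
\end{proposition}
\begin{proof}
Put $\delta_n=2^{-n-1}\epsilon$ and $\Gamma_0=\Gamma$. We construct continuous families $\Gamma_n$ with $\Gamma_n(p)$ admissible for $\tau(p)$.

Given $\Gamma_n$ and $p$, choose $\mu_p$ representing $\tau(p)$ with $G(\mu_p)\leq\Gamma_n(p)$. A local section through $\mu_p$ gives a continuous family $\mu_p(q)$ representing $\tau(q)$, for $q$ near $p$, with $\mu_p(p)=\mu_p$. Since $\Gamma_n(p)$ is uniformly positive, there is a neighbourhood $W_p$ of $p$ on which
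\[
 G(\mu_p(q))\leq e^{\delta_n(q)}\Gamma_n(q).
\]
Take a locally finite partition of unity $\lambda_i$ with supports in sets $W_{p_i}$, and define
\[
 \Gamma_{n+1}(q)=\sum_i\lambda_i(q)\,G(\mu_{p_i}(q)).
\]
This family is continuous and satisfies $\Gamma_{n+1}\leq e^{\delta_n}\Gamma_n$. By Theorem~\ref{thm-A}, $\Gamma_{n+1}(q)$ is admissible for $\tau(q)$.

Let $d_n(q)=\esssup_X\sqrt{\det\Gamma_n(q)}\geq1$. Lemma~\ref{matrices}(ii) gives
\[
 d_{n+1}-1\leq\tfrac12e^{\delta_n}(d_n-1)+\tfrac12(e^{\delta_n}-1).
\]
Here $\frac12e^{\delta_n}\leq\frac12e^{1/2}<1$, and $d_0$ is locally bounded. So $d_n\to1$ locally uniformly on $Z$. For $l\geq n$, Lemma~\ref{matrices}(i) gives
\[
 e^{-2^{-n}\epsilon}d_n^{-2}\,\Gamma_n\leq\Gamma_l\leq e^{2^{-n}\epsilon}\,\Gamma_n .
\]
Thus $\Gamma_n$ converges in norm, locally uniformly on $Z$, to a continuous family $\Gamma_\infty\leq e^\epsilon\Gamma$ of determinant one. By Lemma~\ref{closed}, $\Gamma_\infty(p)$ is admissible for $\tau(p)$. Hence $\Gamma_\infty(p)=G(\mu(p))$ for a representative $\mu(p)$ of $\tau(p)$. Lemma~\ref{dictionary}(ii) shows that $\mu$ is continuous.

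When $\tau$ is constant, take $\mu_p(q)=\mu_p$. Then $\Gamma_n\leq\Gamma^*$ implies $\Gamma_{n+1}\leq\Gamma^*$, which proves the last assertion.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-D}}
\begin{proof}[Proof of Theorem~\ref{thm-D}]
Part (i) is Corollary~\ref{isotopy}.

For (ii), fix an admissible field $\Gamma^*$ and $f_*\in\cF(\Gamma^*)$. Apply Proposition~\ref{selection} with constant $\tau$ and
\[
 Z=\cF(\Gamma^*)\times(0,1),\qquad
 \Gamma(f,s)=(1-s)G_f+sG_{f_*},\qquad\epsilon(f,s)=s(1-s).
\]
We obtain a continuous $H:Z\to\cF(\Gamma^*)$ with $G_{H(f,s)}\leq e^{s(1-s)}\Gamma(f,s)$. As $(f,s)\to(g,0)$, the right side converges in norm to $G_g$, which has determinant one. Lemma~\ref{matrices}(i) shows that $G_{H(f,s)}\to G_g$. In the same way, $G_{H(f,s)}\to G_{f_*}$ as $s\to1$. So $H$ extends to a contraction of $\cF(\Gamma^*)$. The two special cases are $\Gamma^*=K(\tau)I$ and $\Gamma^*=KI$.

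For (iii), the function $K(\tau)$ is continuous on $T(X)$, since $\frac12\log K(\tau)$ is the distance to the base point. Proposition~\ref{selection} with $Z=T(X)$ and $\Gamma(\tau)=K(\tau)I$ gives the section.

A change of base surface is an isometry, so it suffices to contract balls about the base point. Put $k(\tau)=\tanh(\frac12\log K(\tau))$, and let $\mathcal B$ be $\{k<r\}$ or $\{k\leq r\}$, where $0<r<1$. Apply Proposition~\ref{selection} on $\mathcal B\times(0,1]$ with $\Gamma(\tau,s)=K(\tau)I$ and $\epsilon(\tau,s)=sr$. The resulting representatives satisfy $\|\mu(\tau,s)\|_\infty\leq k(\tau)+sr/2$. Therefore
\[
 (1-s)\|\mu(\tau,s)\|_\infty\leq(1-s)r+sr/2<r .
\]
Let $H(\tau,s)\in\mathcal B$ be the class of $(1-s)\mu(\tau,s)$. Then $H(\tau,1)$ is the base point. At almost every point, the pseudohyperbolic distance between $\mu=\mu(\tau,s)$ and $(1-s)\mu$ is
\[
 \frac{s|\mu|}{1-(1-s)|\mu|^2}\leq\frac s{1-r}.
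\]
So $H(\tau,s)\to\tau$ uniformly in the Teichm\"uller metric as $s\to0$, and $H$ extends to a contraction of $\mathcal B$.
\end{proof}

\section{Factorisation of trivial maps}
\subsection{A stretch of the strip}
\begin{example}[Necessity of the sum condition]\label{strip}
Identify $\D$ conformally with $S=\{x+iy:0<y<1\}$. For $K>1$, put $y_0=1/(K+1)$ and
\[
 f(x+iy)=x+i\alpha(y),\qquad\alpha(0)=0,\qquad
 \alpha'=\begin{cases}K,&0<y<y_0,\\ 1/K,&y_0<y<1.\end{cases}
\]
Then $\alpha(1)=1$, so $f$ is trivial and $K$-quasiconformal. In the vertical direction, $G_f[i]=\alpha'$.

Suppose $f=f_2\circ f_1$, with $f_j$ trivial and $K(f_j)\leq K_j$. Then $G_{f_1}\leq K_1I$ and $G_{f_1}\leq K_2G_f$. Hence
\[
 G_{f_1}[i]\leq\omega(y):=\begin{cases}K_1,&0<y<y_0,\\ K_2/K,&y_0<y<1.\end{cases}
\]
Apply \eqref{RS} to $f_1$ and $\phi=-e^{-\epsilon z^2}dz^2\in Q(S)$. Here $|\phi|=e^{-\epsilon(x^2-y^2)}$ and $e_\phi=ie^{i\epsilon xy}$, so $G_{f_1}[e_\phi]\leq\omega(y)+2K_1\epsilon|x|$. The integral of $\epsilon|x||\phi|$ stays bounded as $\epsilon\downarrow0$. Divide \eqref{RS} by $\sqrt{\pi/\epsilon}$ and pass to the limit to obtain
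\[
 1\leq\int_0^1\omega(y)\,dy=\frac{K_1+K_2}{K+1}.
\]
\end{example}

\subsection{Proof of Theorem~\ref{thm-E}}
\begin{proof}[Proof of Theorem~\ref{thm-E}]
We use induction on $n$. If $K_1\geq K$, which includes the case $n=1$, take $f_1=f$ and let the other factors be the identity. Otherwise put $s=(K_1-1)/(K-1)$. Theorem~\ref{thm-A}, applied to $\id$ and $f$, gives a trivial map $f_1$ with $G_{f_1}\leq(1-s)I+sG_f$. Since $G_f\leq KI$ and $I\leq KG_f$,
\[
 G_{f_1}\leq K_1I,\qquad G_{f_1}\leq\bigl((1-s)K+s\bigr)G_f=(K+1-K_1)G_f .
\]
By Lemma~\ref{dictionary}, $K(f_1)\leq K_1$ and the trivial map $f\circ f_1^{-1}$ is $(K+1-K_1)$-quasiconformal. The numbers $K_2,\dots,K_n$ satisfy \eqref{sum} for this smaller bound, so the induction hypothesis applies. Example~\ref{strip} proves the last assertion.
\end{proof}

\end{document}
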